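\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}

\def\C{{\bf C}}
\def\Q{{\bf Q}}
\def\Zt{{\bf Z}/2{\bf Z}}
\def\cH{{\mathcal H}}
\def\cE{{\mathcal E}}
\def\cG{{\mathcal G}}
\def\cU{{\mathcal U}}
\def\cV{{\mathcal V}}
\def\fm{{\mathfrak m}}
\def\del{\partial}
\def\MF{\mathrm{MF}}
\def\Jac{\mathrm{Jac}}
\def\Gr{\mathrm{Gr}}
\def\Hom{\mathrm{Hom}}
\def\ad{\mathrm{ad}\,}
\def\pf{\noindent{\bf Proof.} }

\begin{document}

\title{Orbifolding Frobenius Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We attach a holomorphic Frobenius manifold to every isolated hypersurface
singularity with a finite group of volume preserving linear symmetries. It has
a coordinate for each state of the orbifold, twisted or untwisted, and it
contains the fixed locus of Saito's Frobenius manifold. The singularity need
not be quasi--homogeneous and the group need not be abelian. The main step is
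a general convergence theorem: for a smooth and proper $\Zt$--graded
Calabi--Yau category whose Hodge--to--de Rham spectral sequence degenerates,
the formal Frobenius manifold of every primitive form converges.
\end{abstract}

\maketitle

\section*{Introduction}

The Milnor ring of an isolated singularity $f$ is the tangent algebra, at one
point, of a complex Frobenius manifold. This manifold is the base of the
semiuniversal unfolding, with the flat structure given by a primitive form
[S1, S2, He]. When a finite group $G$ preserves $f$, Kaufmann [Ka] showed how
to orbifold the Milnor ring. One adds a twisted sector for each $g\in G$, the
Milnor ring of the restriction of $f$ to the fixed space of $g$, and takes
invariants. Mirror symmetry asks for the Frobenius manifold of the orbifold,
and [Ka] points to the passage from type $A$ to type $D$ as the model case.
The difficulty is that a twisted class is not a function, so one cannot
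deform $f$ by it.

The algebra has since been studied in detail [BTW, Sh3, HLL]. The manifold was
treated for type $A$ with an involution by Lee [Le], and axiomatically for cusp
polynomials by Basalaev and Takahashi [BT]. Tu [T2] deformed the category
$\MF_G(f)$ of equivariant matrix factorizations instead of the function. He
found a primitive form, and so a formal Frobenius manifold, when $f$ is an
invertible polynomial and $G$ is a diagonal subgroup of $SL_n$. This leaves two
questions. Do primitive forms exist for other pairs $(f,G)$? And do the
resulting power series converge, so that a twisted parameter can be given a
non--zero value?

We answer both for every isolated singularity and every finite
$G\subset SL_n$ preserving it (Theorem \ref{main}). There is a germ of a
holomorphic Frobenius supermanifold with Euler field whose tangent algebra is
the orbifold algebra. Its untwisted part is the fixed locus of $G$ in Saito's
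manifold. The variants with discrete torsion and with a twist of the parity are
covered in \ref{torsion}.

Convergence is proved for all smooth and proper $\Zt$--graded Calabi--Yau
categories with the degeneration property (Theorem \ref{conv}). The earlier
convergence theorems rest on semi--simplicity [Co], on a condition that the
algebra be generated by directions already under control [HM], or on harmonic
theory on a compact manifold [CZ]. None of these is available for a general
orbifold. Moreover, without an integer grading the Gauss--Manin connection is
only a formal series in the equivariant parameter $u$.

The proof has three parts. Homological smoothness gives a contraction of the
Hochschild complex which acts only on the two ends of a word, and therefore
commutes with derivations up to bounded operators. This makes the versal
deformation converge. Next, the coefficient of $u^k$ in the connection grows at
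most like $C^kk!$. Finally, division by $u$ behaves on such series like a
derivative. The equation for the flat structure is thus of Cauchy--Kovalevskaya
type, and its solution converges in the deformation parameters.

Several ingredients are taken from elsewhere. The formal theory is due to
Barannikov and Kontsevich [BK, Ba] and, for categories, to
[Ge, KS, KKP, Sh2, She, CLT, AT]. Formal unobstructedness is known [Iw, T2], as
is degeneration for $\MF_G(f)$ [HP]. The convergence of deformations follows the
pattern of Kuranishi's theorem. Birkhoff factorization of series with factorial
growth is used in quantum cohomology in [CI]. Our primitive forms combine
M.~Saito's opposite filtrations [S2] with induction from cyclic subgroups as in
[TV]. We work in genus zero and on the $G$--invariants, and we make no claim
that the primitive form is unique.

Paragraph 1 recalls the formal theory. Paragraphs 2 and 3 prove convergence.
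Paragraph 4 treats singularities, and the last paragraph has two examples.

\section{Frobenius Manifolds and Calabi--Yau Algebras}

All vector spaces are complex and $\Zt$--graded. Commutators are graded and
Koszul signs are suppressed. Parameters may be odd. The identities recalled
below are multilinear, so they extend to odd parameters by the sign rule.

\subsection{Hochschild complexes}

\subsubsection{Definition}
By an {\em algebra} we mean a finite dimensional, minimal, strictly unital
$A_\infty$--algebra $(A,m)$ which is smooth, i.e.\ perfect as a bimodule. Every
smooth and proper $\Zt$--graded dg category is Morita equivalent to one. We use
normalized Hochschild cochains $C^*(A)$ and chains $(C_*(A),b,B)$, and put
$$
\cH(A)=H(C_*(A)[[u]],\,b+uB),\qquad \mu=\dim HH_*(A).
$$
The algebra is {\em Calabi--Yau} if the bimodules $A$ and $A^*$ are isomorphic
up to shift. It has the {\em degeneration property} if $\cH(A)$ is free over
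$\C[[u]]$. An algebra with both properties has a cyclic model [KS].

\subsubsection{Deformations and connections}
\label{facts}
Let $R=\C[[t_1,t_2,\dots]]$ be a power series ring in finitely many variables,
with maximal ideal $\fm$. A {\em deformation} is an element
$\delta\in\fm\, C^*(A)[[t]]$ with $[m+\delta,m+\delta]=0$. Curvature is allowed.
A cochain $\varphi$ acts on cochains and chains by the Lie derivative
$L_\varphi$, and the deformed differential on chains is $b_\delta=b+L_\delta$.
The module $\cE=H(C_*(A)[[t,u]],b_\delta+uB)$ carries the flat connection
\begin{equation}
\label{GGM}
\nabla_a=\del_a-\frac{\iota\{\del_a\delta\}}{u},\qquad
\nabla_u=\del_u+\frac{1-\Lambda}{2u}
+\frac{\iota\{\sum_k(2-k)(m+\delta)_k\}}{2u^2}.
\end{equation}
Here $\Lambda$ multiplies $a_0|a_1|\cdots|a_k$ by $k+1$, and
$\iota\{\varphi\}=b\{\varphi\}+uB\{\varphi\}$. Both summands first apply
$\varphi$ to a segment not containing $a_0$. The cap product $b\{\varphi\}$ then
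applies $m+\delta$ to a cyclic segment containing the result and $a_0$. The
operator $B\{\varphi\}$ instead rotates the chain and puts $1$ in front.

There is a horizontal pairing $K$ on $\cE$ with values in $R[[u]]$, sesquilinear
for $u\mapsto-u$. On two chains it is the supertrace of the operator on $A$ in
which the first chain acts from the left and the second from the right. It is
non--degenerate modulo $(u,\fm)$, where it is the Mukai pairing
$\langle\,,\rangle$. For a Calabi--Yau algebra with the degeneration property it
is graded symmetric. These structures are compatible with base change and gauge
equivalence, and dg functors induce horizontal maps. See
[Ge, Sh1, Sh2, She, CLT, AT].

\subsubsection{Remark}
\label{gen}
Cap products are self--adjoint for the Mukai pairing. So this pairing identifies
the $HH^*(A)$--module $HH_*(A)$ with the space of bimodule morphisms $A\to A^*$.
We call a homogeneous $\omega\in HH_*(A)$ a {\em generator} if its morphism is
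invertible, i.e.\ if the form $(a,a')\mapsto\langle aa',\omega\rangle$ on $A$ is
non--degenerate. Generators exist exactly when $A$ is Calabi--Yau, and they are
then the free generators of the module $HH_*(A)$.

\subsection{The formal Frobenius manifold}

\subsubsection{Definition}
An {\em opposite module} for $\cH=\cH(A)$ is a graded subspace
$\cH_-\subset\cH[u^{-1}]$, stable under $u^{-1}$ and $u\nabla_u$, with
$$
\cH[u^{-1}]=\cH\oplus\cH_-,\qquad K(\cH_-,\cH_-)\subset u^{-2}\C[u^{-1}].
$$
Then $HH_*(A)\simeq\cH\cap u\cH_-\simeq u\cH_-/\cH_-$, and $u\nabla_u$ induces an
endomorphism $\cV$ of the last space. A {\em primitive pair} is an opposite
module together with a generator $\omega$ which is an eigenvector of $\cV$. These
are the data of a categorical primitive form [AT, Theorem 1.1].

\subsubsection{Construction}
\label{constr}
We recall the construction of [S1, S2, Ba]; see also [AT, T2]. Let $\delta$ be
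{\em versal}, i.e.\ let the classes of the $\del_a\delta|_{t=0}$ be a basis of
$HH^*(A)$, and let $\cE$ be free of rank $\mu$. Extend $\cH_-$ over $R$ by
parallel transport. A basis $s$ of $\cH\cap u\cH_-$ extends uniquely to a basis
$s(t)$ of $\cE$ which is congruent modulo $\cH_-$ to the parallel transport of
$s$. In this basis
\begin{equation}
\label{birk}
\nabla_a=\del_a+u^{-1}C_a(t),\qquad
\nabla_u=\del_u+u^{-2}\cU(t)+u^{-1}\cV .
\end{equation}
Flat coordinates $\tau$, with values in $HH_*(A)$, the product and the Euler
field $E$ are defined by
\begin{equation}
\label{frob}
\del_a\tau=-C_a\omega,\quad \tau(0)=0,\qquad
C_{X\circ Y}=-C_XC_Y,\qquad C_E=-\cU .
\end{equation}
The metric is the pull--back of the Mukai pairing by $\tau$. This is a formal
Frobenius supermanifold with tangent algebra $HH^*(A)$. Its charge is determined
by the eigenvalue of $\omega$. In flat coordinates it does not depend on
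$\delta$ or on the model of $A$.

\section{Convergent Deformations}

In this paragraph we put norms on the Hochschild complexes and construct a
convergent versal deformation.

\subsection{Norms}

\subsubsection{Notation}
Let $T=\C\langle\!\langle x_1,\dots,x_d\rangle\!\rangle$ be the completed tensor
algebra on the dual of $(A/\C1)[1]$. For a finite dimensional space $M$ put
$C(M)=T\otimes M$. Then $C(A)=C^*(A)$, and $C(A^*)$ is the dual of $C_*(A)$. Let
$F^k$ consist of the series in words of length at least $k$. For $0<r\le1$ put
$$
\Big\|\sum_w w\otimes c_w\Big\|_r=\sum_w\|c_w\|\,r^{|w|}.
$$
A series {\em converges} if one of these norms is finite. If $\Lambda$ multiplies
words of length $k$ by $k+1$, then
\begin{equation}
\label{cauchy}
\|\Lambda c\|_{r'}\le\|c\|_r/(r-r')\qquad(r'<r).
\end{equation}

The {\em deletion} $\del_{x_i}$ removes an initial letter $x_i$ and kills the
other words. A {\em multiplier} $C(M)\to C(M')$ is an operator
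$c\mapsto\sum_{v,w}v\,a_{v,w}(c)\,w$ with $a_{v,w}\in\Hom(M,M')$. Its {\em order}
is the least $|v|+|w|$ which occurs. Its norm is at most
$\sum\|a_{v,w}\|r^{|v|+|w|}$.

A cochain $\varphi$ defines a derivation $\hat\varphi$ of $T$. On $C(A)$ and on
$C(A^*)$, the Lie derivative $L_\varphi$ is the sum of $\pm\hat\varphi$ and a
multiplier of norm at most $Cr^{-1}\|\Lambda\varphi\|_r$. On $C(A)$ it is
$\ad\varphi$. We write $D$ for the Hochschild differential on either complex.

The derivation $\hat\varphi$ is not bounded. However
$$
[\hat\varphi,\del_{x_j}]=\pm\sum_i\del_{x_j}\circ\hat\varphi(x_i)\circ\del_{x_i},
$$
where the middle factor is a left multiplication. The commutator of
$\hat\varphi$ with a multiplier is obtained by applying $\hat\varphi$ to the
words $v,w$. So if $H$ is a finite sum of products of deletions and polynomial
multipliers, there are constants $C,c$ with
\begin{equation}
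\label{comm}
\|H\|_r\le Cr^{-c},\qquad \|[L_\varphi,H]\|_r\le Cr^{-c}\|\Lambda\varphi\|_r .
\end{equation}

\subsubsection{Lemma}
\label{homotopy}
Let $M=A$ or $A^*$. There are an integer $\ell$ and an operator $H$ on $C(M)$ as
in (\ref{comm}), zero on words of length less than $\ell$, such that
$$
[D,H]=1-N\quad\mbox{on }F^\ell .
$$
Here $N$ is a sum of deletions of $\ell$ letters followed by multipliers of order
greater than $\ell$. If $m$ converges, then $\|N\|_r=O(r)$.

\medskip
\pf
A strictly unital $A_\infty$--bimodule structure on a finite dimensional space
$M$ is the same as a differential on the free module $P=M\otimes T^e$ over the dg
algebra $T^e=T\hat\otimes T^{op}$. We have $C(M)=P\otimes_{T^e}T$, and
pre--morphisms of bimodules act on these complexes as multipliers.

The ideal $F^j\subset T$ is stable under the differential, and it is free as a
one--sided module on the words of length $j$. Hence
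$P\cdot(F^j\hat\otimes T^{op})$ is again a finite free dg module. It defines a
bimodule $M_j$, and deletion of $j$ letters identifies $F^jC(M)$ with $C(M_j)$.
The inclusions are morphisms $M_{j+1}\to M_j$ of positive order. They vanish on
the underlying complexes, so they are killed by the functor
$\Hom(-,(A^e)^*)=H(-)^*$ on the derived category.

Since $A$ is smooth and finite dimensional, $A$ and $A^*$ are perfect bimodules.
By duality both lie in the thick subcategory generated by $(A^e)^*$. Say $M$ is a
summand of an object built from sums of shifts of $(A^e)^*$ in $\ell$ steps.
Induction on $\ell$ shows that a composite of $\ell$ morphisms as above is killed
by $\Hom(-,M)$. This is the ghost lemma, cf.\ [Ro]. Therefore $M_\ell\to M$ is
zero in the derived category. Over a field this means that it equals $[D,\kappa]$
for a multiplier $\kappa$.

Let $\kappa_0$ consist of the terms of $\kappa$ with $|v|+|w|\le\ell$, and let $H$
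be $\kappa_0$ on $F^\ell C(M)=C(M_\ell)$. Then $N=[D,\kappa-\kappa_0]$ has order
greater than $\ell$ as a multiplier on $C(M_\ell)$. It is also the difference of
the inclusion and $[D,\kappa_0]$, so it converges when $m$ does. Its norm is then
$O(r^{\ell+1})$, while the deletions have norm $O(r^{-\ell})$. \qed

\subsubsection{Proposition}
\label{model}
Every algebra is isomorphic to one for which $m$ converges.

\medskip
\pf
We use Newton's method, with $H$ and $\ell$ from Lemma \ref{homotopy} for $M=A$.
Let $L$ be large and let $m^0$ be the part of $m$ of arity less than $L$.

Consider $m'$ with $m'-m\in F^{L-\ell}$ and $e=\frac12[m',m']\in F^L$. Put
$D'=\ad m'$. The operator $U=[D',H]$ on $F^\ell$ differs from $1$ by an operator
which raises the length, so it is invertible. Put $y=U^{-1}e$ and $m''=m'-Hy$. We
have $D'e=0$ and $D'^2=\ad e$. Hence $UD'y=[H,\ad e]y$, and the new error is
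$$
e''=\tfrac12[m'',m'']=HU^{-1}[H,\ad e]\,y+\tfrac12[Hy,Hy].
$$
It lies in $F^{2L-2\ell-1}\subset F^L$, so the step can be repeated. Suppose
$r_0/2\le r'<r\le r_0$ and $\|U-1\|\le\frac12$ at the radii $r,r'$. By
(\ref{cauchy}) and (\ref{comm}),
$$
\|e''\|_{r'}\le \frac{Cr_0^{-c}}{r-r'}\,\|e\|_r^2,\qquad
\|\Lambda(m''-m')\|_{r'}\le\frac{Cr_0^{-c}}{r-r'}\,\|e\|_r ,
$$
with new constants $C,c$ depending only on $H$.

Start with the polynomial $m^0$ and use the radii $r_j=r_0(1+2^{-j})/2$. At the
start $\|e\|_{r_0}=O(r_0^L)$, and $\|U-1\|_r=O(r)$ as in Lemma \ref{homotopy}. The
norms $\epsilon_j$ of the errors satisfy
$\epsilon_{j+1}\le C2^{j+2}r_0^{-c-1}\epsilon_j^2$. Fix $L$ large in terms of $c$
and $\ell$, and then take $r_0$ small. The $\epsilon_j$ decrease doubly
exponentially, and by (\ref{comm}) the corrections keep $\|U-1\|\le\frac12$. The
limit is a convergent $A_\infty$--structure $m^\infty$ with
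$m^\infty-m\in F^{L-\ell}$.

It remains to compare it with $m$. Let $m+\eta$ be an $A_\infty$--structure with
$\eta\in F^k$ and $k\ge2\ell+2$. Then $D\eta\in F^{2k-1}$. The cochain
$\gamma=H(1-N)^{-1}\eta$ lies in $F^{k-\ell}$, and
$\eta-D\gamma=H(1-N)^{-1}D\eta$. So $\exp(\ad\gamma)(m+\eta)-m$ lies in
$F^{2k-2\ell-1}\subset F^{k+1}$. The product of these gauge transformations
converges adically and takes $m^\infty$ to $m$. \qed

\subsection{Tame contractions}
From now on $m$ converges. Extend $N$ by zero to the short words. Fix $r_2$ so
small that $\|\Lambda m\|_{2r_2}<\infty$ and $\|N\|_r\le\frac12$ for
$r\le2r_2\le1$, for both choices of $M$. Put $r_1=r_2/2$.

\subsubsection{Definition}
An adically continuous operator $Z$ on $C(M)$ is {\em tame} if there is a
constant $C$ with $\|Z\|_r\le C$ and
$\|[L_\varphi,Z]\|_r\le C\|\Lambda\varphi\|_r$ for all $\varphi$ and all
$r\in[r_1,r_2]$.

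Tame operators form an algebra. It contains $H$ and $N$. It contains $(1-N)^{-1}$,
by the formula for the commutator with an inverse. It also contains the operators
$c\mapsto\lambda(c)v$ where $\lambda$ depends on finitely many coefficients and
$\|v\|_{2r_2}<\infty$. For the last point, note that $L_\varphi$ lowers the length
by at most one.

\subsubsection{Proposition}
\label{tame}
Let $M=A$ or $A^*$. There are chain maps $i:H(C(M))\to C(M)$ and
$p:C(M)\to H(C(M))$, bounded for $r\in[r_1,r_2]$, and a tame operator $h$, with
$$
pi=1,\qquad [D,h]=1-ip .
$$

\pf
Put $h_1=H(1-N)^{-1}$. On $F^\ell$ the operator $1-N$ commutes with $D$, so
$[D,h_1]=1$ there. The chain map $J=1-[D,h_1]$ thus vanishes on $F^\ell$. It has
finite rank, and its image consists of series of finite norm at $2r_2$. Let $\Pi$
be the projection onto the generalized eigenspace of $J$ for the eigenvalue $1$.
It is a polynomial in $J$ without constant term, and $1-\Pi=(1-J)q(J)$ for a
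polynomial $q$. Hence $[D,h_1q(J)]=1-\Pi$. To $h_1q(J)$ add a contraction of the
finite dimensional complex $\Pi C(M)$ onto its cohomology, composed with $\Pi$.
\qed

\subsection{The versal deformation}
Put $\Theta=\sum_{a=1}^\mu t_a\del_a$. The following form of the abstract
Cauchy--Kovalevskaya theorem, cf.\ [Ni], will be used twice.

\subsubsection{Lemma}
\label{CK}
Let $X_r$ and $Y_r$, for $r_1\le r\le r_2\le1$, be scales of Banach spaces with
norms increasing in $r$. Let $\del:X_r\to Y_{r'}$ be linear of norm at most
$c/(r-r')$ for $r'<r$. Let $\Phi_a(t,y)$ be power series in which the coefficient
of $t^\alpha$ of degree $k$ in $y$ is a $k$--linear map $Y_r^k\to X_r$ of norm at
most $C^{1+|\alpha|+k}$, for all $r$. Then the formal solution of
$$
\Theta x=\sum_at_a\Phi_a(t,\del x),\qquad x(0)=0,
$$
converges in $X_r$ near $t=0$, for each $r<r_2$.

\medskip
\pf
Let $x_j$ be the part of degree $j$ in $t$, normed by the sum over monomials. The
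equation determines it recursively. Put $\sigma=r_2-r$ and
$a_j=\sup_r\sigma^{j-1}\|jx_j\|_r$. Estimating at the radius $r+\sigma/j$ gives
$\|\del x_j\|_r\le 3c\,a_j\sigma^{-j}$. The part of degree $j$ of the right side
involves products of $\del x_{j_i}$ with $\sum j_i\le j-1$, and $\sigma\le1$. So
$a(z)=\sum a_jz^j$ is majorized by the solution of
$$
a=\mu Cz\,(1-Cz)^{-\mu}(1-3cCa)^{-1}.
$$
This solution converges by the implicit function theorem. \qed

\subsubsection{Notation}
For $\delta\in\fm\,C^*(A)[[t]]$ put, on $C(M)[[t]]$,
$$
D_\delta=D+L_\delta,\qquad J_\delta=1-[D_\delta,h]=ip-[L_\delta,h],
$$
$$
\Pi_\delta=\frac1{2\pi\sqrt{-1}}\oint_{|\lambda-1|=1/2}(\lambda-J_\delta)^{-1}d\lambda .
$$
The resolvent is expanded in powers of $[L_\delta,h]$. The operator $\Pi_\delta$ is
a projection, and $\Pi_\delta i$ is an isomorphism from a free module of rank $\mu$
onto its image. If $D_\delta^2=0$, then $\Pi_\delta$ commutes with $D_\delta$. Its
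kernel is then acyclic, since $1-J_\delta$ is invertible and null--homotopic there.

\subsubsection{Proposition}
\label{versal}
Let $A$ be Calabi--Yau with the degeneration property, and let $\varphi_a$ be a
basis of $HH^*(A)$. The solution of
\begin{equation}
\label{ode}
\Theta\delta=\sum_at_a\,\Pi_\delta\, i\varphi_a,\qquad\delta(0)=0,
\end{equation}
is a versal deformation. The module $\cE$ is free of rank $\mu$, and
$D_\delta\Pi_\delta=0$ for $M=A$ and for $M=A^*$. For each $r<r_2$ the series
$\delta$ converges in the norm $\|\ \|_r$ near $t=0$.

\medskip
\pf
Since $h$ is tame, $\Pi_\delta$ is a power series in $\Lambda\delta$ with
geometrically bounded coefficients. Convergence follows from Lemma \ref{CK} with
$\del=\Lambda$. The remaining statements are formal and hold for any contraction.

Suppose that $\delta$ is a deformation over $R_k=R/\fm^k$. This is true for $k=1$.
The operator $\Theta-u^{-1}\iota\{\Theta\delta\}$ commutes with $b_\delta+uB$ on
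$C_*(A)((u))\otimes R_k$. It preserves the $\fm$--adic filtration and acts by $j$
on the $j$--th graded piece. So the spectral sequence of this filtration
degenerates. By the degeneration property, the periodic homology has dimension
$\mu\dim R_k$ over $\C((u))$.

The Hochschild homology over $R_k$ has at least this dimension, by the $u$--adic
filtration. It has at most this dimension, by the $\fm$--adic one. Hence the
differential transferred from $b_\delta+uB$ to $HH_*(A)\otimes R_k[[u]]$ is zero.
In particular a generator $\omega$ lifts to a cycle over $R_k$. Cap product with
the lift is a chain map from cochains to chains. It is a quasi--isomorphism modulo
$\fm$, and therefore a quasi--isomorphism.

So for both choices of $M$ the cohomology of $D_\delta$ over $R_k$ has dimension
$\mu\dim R_k$. This is the dimension of the image of $\Pi_\delta$, whence
$D_\delta\Pi_\delta\equiv0$ modulo $\fm^k$. By (\ref{ode}),
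$$
\Theta\big(D\delta+\tfrac12[\delta,\delta]\big)=D_\delta\Theta\delta\equiv0
\pmod{\fm^{k+1}} .
$$
Thus $\delta$ is a deformation over $R_{k+1}$, and the induction continues. It is
versal because $\del_a\delta|_{t=0}=i\varphi_a$. \qed

\section{Convergence of the Frobenius Structure}

We keep the hypotheses and the deformation of Proposition \ref{versal}.

\subsection{Gevrey series}

\subsubsection{Definition}
For $a=\sum a_{\alpha,k}t^\alpha u^k$ put
$$
\|a\|_{\epsilon,\rho}=\sum|a_{\alpha,k}|\,\epsilon^{|\alpha|}\rho^k/k!\,.
$$
We call $a$ {\em Gevrey} if this is finite for some $\epsilon,\rho>0$. The norms are
submultiplicative, so the Gevrey series form a local ring. Let $\cG_\rho$ be the
Banach algebra of series in $u$ alone with $\|a\|_\rho<\infty$. The operator
$Sa=(a-a|_{u=0})/u$ satisfies
\begin{equation}
\label{S}
\|Sa\|_{\rho'}\le\|a\|_\rho/(\rho-\rho')\qquad(\rho'<\rho),
\end{equation}
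since $(k+1)\rho'^k(\rho-\rho')\le\rho^{k+1}$.

\subsubsection{Proposition}
\label{gevrey}
The module $\cE$ has a basis in which $\nabla_a=\del_a+u^{-1}\Gamma_a$ and
$\nabla_u=\del_u+u^{-2}\Gamma_u$ with Gevrey matrices $\Gamma_a,\Gamma_u$.

\medskip
\pf
It suffices to treat the dual module. This is the cohomology of $C(A^*)[[t,u]]$
with differential $D_\delta+uB$, where we keep the names of the operators for their
transposes. Put
$$
i_\delta=\Pi_\delta i,\qquad p_\delta=(p\Pi_\delta i)^{-1}p\Pi_\delta,\qquad
h_\delta=h(1-J_\delta+\Pi_\delta)^{-1}(1-\Pi_\delta).
$$
By Proposition \ref{versal} we have $D_\delta i_\delta=0$, $p_\delta D_\delta=0$,
$p_\delta i_\delta=1$ and $[D_\delta,h_\delta]=1-i_\delta p_\delta$. Fix
$r_3\in(r_1,r_2)$, and give $t^\alpha$ the weight $\epsilon^{|\alpha|}$ with
$\epsilon$ small. These three operators are then bounded, uniformly for
$r\in[r_1,r_3]$.

Now apply the perturbation lemma, in the form without side conditions [Cr]. The
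maps
$$
i_u=\sum_k(-uh_\delta B)^ki_\delta,\qquad p_u=\sum_kp_\delta(-uBh_\delta)^k
$$
are quasi--isomorphisms between our complex and a complex which is free of rank
$\mu$. The differential of the latter vanishes, because the cohomology is free of
rank $\mu$. So $i_u$ gives a basis of the cohomology, in which the connection
matrices are $(p_ui_u)^{-1}p_u\nabla i_u$.

The transpose of $B$ cuts a word of length $k$ in $k$ ways, so
$\|Bc\|_r\le C\|\Lambda c\|_r$. Consider a product of $k$ factors $B$, alternating
with bounded operators. Divide an interval of radii into $k$ equal parts and use
(\ref{cauchy}) on each. The product maps the space of the larger radius to that of
the smaller one with norm at most $C^{k+1}k^k$, hence at most $C'^{k+1}k!$.

The other operators in (\ref{GGM}) occur once in each term of $p_u\nabla i_u$. The
transpose of $b\{\varphi\}$ is a convergent multiplier. The transpose of
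$B\{\varphi\}$ involves the choice of a cut and of a letter, so
$\|B\{\varphi\}c\|_r\le C\|\varphi\|_r\|\Lambda^2c\|_r$. These operators and
$\Lambda$ therefore cost one fixed decrease of the radius. The derivative $\del_a$
costs one fixed decrease of $\epsilon$, and $\del_u$ preserves Gevrey bounds. Thus
$p_ui_u$, $up_u\nabla_ai_u$ and $u^2p_u\nabla_ui_u$ are Gevrey. The first is $1$
modulo $u$, so its inverse is Gevrey as well. \qed

\subsubsection{Lemma}
\label{regular}
Consider a connection over $\C((u))$ with a regular singularity, whose matrix is
Gevrey up to a power of $u$. Then its horizontal sections are Gevrey up to a power
of $u$.

\medskip
\pf
Some lattice is stable under $u\nabla_u$. Truncating a basis of it at a high order,
we find a basis of the same lattice whose entries are Laurent polynomials. In this
basis a horizontal section satisfies $uy'=Zy$ with $Z=\sum_{j\ge0}Z_ju^j$ Gevrey.
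This reads
$$
(k-Z_0)y_k=\sum_{j\ge1}Z_jy_{k-j}.
$$
Choose $k_0\ge0$ with $\|(k-Z_0)^{-1}\|\le1$ for $k\ge k_0$, and $\rho$ with
$\|Z-Z_0\|_\rho<1$. The part of $y$ of order at least $k_0$ is then the fixed point
of a contraction of the space of vectors over $\cG_\rho$. \qed

\subsection{Theorem}
\label{conv}
Let $A$ be a smooth and proper $\Zt$--graded Calabi--Yau algebra with the
degeneration property. For every primitive pair, the formal Frobenius manifold of
\ref{constr} is the completion of a germ of a holomorphic Frobenius supermanifold.

\medskip
\pf
By Proposition \ref{model} we may use a convergent model and the deformation above.
Let $e$ be the basis of Proposition \ref{gevrey}, and write the basis of \ref{constr}
as $s(t)=e\,g(t,u)$.

The connection on $\cH(A)[u^{-1}]$ has a regular singularity. This holds for every
smooth and proper $\Zt$--graded algebra by a theorem of Chen [Ch]. For singularities
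it also follows from Proposition \ref{summand} below. The matrix $g(0,u)$ transforms
$\nabla_u$ from its Gevrey form into the form (\ref{birk}). So it is a horizontal
section of a connection as in Lemma \ref{regular}, and it is Gevrey. Replacing $e$ by
$e\,g(0,u)$, we may assume $g(0,u)=1$.

Comparing the two forms of $\nabla_a$ gives
$$
u\,\del_ag=gC_a-\Gamma_ag .
$$
Let a bar denote the value at $u=0$. Since $C_a$ does not depend on $u$,
\begin{equation}
\label{C}
C_a=\bar g^{-1}\bar\Gamma_a\bar g .
\end{equation}
Applying $S$ to the previous equation, we obtain
$$
\Theta g=\sum_at_a\Big((Sg)\,\bar g^{-1}\bar\Gamma_a\bar g
-\Gamma_a\,(Sg)-(S\Gamma_a)\,\bar g\Big).
$$
Put $x=g-1$ and $\del x=(x,Sx)$, and use the scale of matrices over $\cG_\rho$ for
$\rho$ in an interval of small positive numbers. The matrices $\Gamma_a$ and
$S\Gamma_a$ are convergent series in $t$ with values in these algebras. By (\ref{S}),
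Lemma \ref{CK} applies. So $g$ is Gevrey, and in particular $\bar g(t)$ converges.

By (\ref{C}) the matrices $C_a(t)$ converge, and so does
$\cU=\bar g^{-1}\bar\Gamma_u\bar g$. By (\ref{frob}), $\tau$ is a holomorphic
coordinate system, and the product, the metric and the Euler field are holomorphic.
\qed

\section{Singularities with Symmetries}

It remains to find primitive pairs for orbifolds. We isolate the property of the
Brieskorn lattice which is used in [S2], and observe that it passes to direct
summands.

\subsection{Strict lattices}

\subsubsection{Definition}
A {\em lattice} is a free $\C[[u]]$--module $\cH$ of finite rank with a connection
which has a pole of order at most two, a regular singularity and rational exponents.
Let $C^\alpha\subset\cH[u^{-1}]$ be the generalized eigenspace of $u\nabla_u$ for
$\alpha\in\Q$. Each element of $\cH[u^{-1}]$ is a series in the $C^\alpha$ with
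$\alpha$ bounded below. The leading terms of the elements of $\cH$ span a graded free
$\C[u]$--module
$$
\Gr\,\cH\subset\bigoplus_\alpha C^\alpha .
$$
It has the $\C[u]$--linear endomorphism $\nu$ of degree one given by
$u(u\nabla_u-\alpha)$ on $C^\alpha$. The lattice is {\em strict} if the map
$\Gr\,\cH\to\Gr\,\cH/u\,\Gr\,\cH$ has a graded section which commutes with $\nu$.

\subsubsection{Remarks}
\label{strict}
\begin{itemize}
\item[1)] Direct sums and direct summands of strict lattices are strict. For a
summand, compose the section with the inclusion and the projection.
\item[2)] Let $f$ be an isolated singularity. By [Sh1, Theorem 1.1], $\cH(\MF(f))$ is
the completed Brieskorn lattice of $f$, with the exponents shifted by a constant. The
graded pieces of $\Gr\,\cH$ are the steps $F^p$ of the Hodge filtration on the
generalized eigenspaces of the monodromy on the vanishing cohomology. Multiplication by
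$u$ is the inclusion $F^p\subset F^{p-1}$, and $\nu$ is a multiple of the logarithm of
the unipotent monodromy. This is a morphism of type $(-1,-1)$ of a mixed Hodge
structure [SS, S2, He]. Deligne's splitting $\bigoplus_qI^{p,q}$ of the Hodge filtration
gives the required section. So $\cH(\MF(f))$ is strict.
\end{itemize}

\subsubsection{Lemma}
\label{opposite}
A strict lattice with a non--degenerate, horizontal, graded symmetric pairing $K$ has
an opposite module for which $\cV$ is semi--simple. If a finite group acts on
$(\cH,K)$, this module can be chosen invariant.

\medskip
\pf
Let $W$ be the image of a section as in the definition, averaged over the group.
Horizontality gives $K(C^\alpha,C^\beta)\subset\C u^{\alpha+\beta}$, and it makes $\nu$
self--adjoint. Choose a basis of $\cH$ whose leading terms are a homogeneous basis of
$W$. Its Gram determinant is a unit, whose leading term is the Gram determinant of $W$.
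So $K$ is a perfect $\C[u]$--valued pairing on $\Gr\,\cH=W[u]$.

Let $\eta$ be the constant term of $K|_W$, extended sesquilinearly, and write
$K(a,a')=\eta(Za,a')$. The operator $Z$ has degree zero and is $1$ modulo $u$, so it is
unipotent. It is self--adjoint for $\eta$, and it commutes with $\nu$ and with the group.
Replace $W$ by $Z^{-1/2}W$. Then $K(W,W)\subset\C$.

Put $\cH_-=u^{-1}W[u^{-1}]$. It is stable under $u\nabla_u$, which equals
$\alpha+u^{-1}\nu$ on $C^\alpha$. It is a graded complement of $\Gr\,\cH$ in
$\bigoplus C^\alpha$. Since $\cH$ contains all series of high enough order, $\cH_-$ is a
complement of $\cH$. The condition on $K$ holds, and $\cV$ is the grading of $W$. \qed

\subsection{The lattice of an orbifold}

\subsubsection{Notation}
Let the finite group $G$ act linearly on $V=\C^n$, and let $f$ be an invariant germ with
$f(0)=0$ and an isolated critical point at $0$. Its restriction to the fixed space of any
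subgroup again has an isolated critical point. We write $f^g$ for the restriction to
$V^g$. Let $\MF_G(f)$ be the category of equivariant matrix factorizations over the ring
of formal power series.

We use the following facts from [Dy] and [PV, \S2.5]. Let $A_1$ be an equivariant minimal
model for the endomorphisms of the stabilized residue field. Then $A_1$ and
$A=A_1\rtimes G$ are smooth, and they are Morita equivalent to $\MF(f)$ and $\MF_G(f)$. The
algebra $A_1$ is Calabi--Yau with $HH^*(A_1)=\Jac(f)$. The chain complex of $A$ is graded by
the conjugacy class of the product of the group elements in a chain, and
\begin{equation}
\label{sectors}
HH_*(A)=\bigoplus_{[g]}\big(\Jac(f^g)\otimes\det(V^g)^*\big)^{Z(g)} .
\end{equation}
This is the invariant part of the sum of twisted sectors in [Ka]. The inclusion
$j:A_1\to A$ identifies $HH_*(A_1)^G$ with the summand of the identity.

\subsubsection{Proposition}
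\label{summand}
The algebra $A$ has the degeneration property, and $\cH(A)$ is a strict lattice.

\medskip
\pf
Tensor product with representations makes $\cH(A)$ a module over the ring of class
functions on $G$. Let $C=\langle g\rangle$ and let $\chi$ be a character of $C$. Consider the
composite
$$
\MF_G(f)\to\MF_C(f^g)\to\MF_G(f).
$$
The first functor is restriction. The second is the twist by $\chi$, followed by direct image
and induction. As $C$ acts trivially on $V^g$, the middle category is a product of copies of
$\MF(f^g)$.

The composite is tensor product with $\mathrm{Ind}_C^G(\mathcal O_{V^g}\otimes\chi)$. Resolve
$\mathcal O_{V^g}$ by its Koszul complex. Cyclic homology is additive on exact triangles of
functors. So the composite acts on $\cH(A)$ as the class function
$$
\mathrm{Ind}_C^G\Big(\chi\cdot\sum_k(-1)^k\textstyle\bigwedge^k(V/V^g)^*\Big).
$$
The alternating sum does not vanish at $g$. A linear combination of these functions, over all
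$\chi$, is therefore the characteristic function of the class of $g$. Summing over the classes,
we see that the identity of $\cH(A)$ factors by horizontal maps through a finite sum of lattices
$\cH(\MF(f^g))$. So $\cH(A)$ is a direct summand of this sum, and \ref{strict} applies. \qed

\subsection{Theorem}
\label{main}
Let $f$ be an isolated singularity on $V=\C^n$ and let $G\subset SL(V)$ be a finite group
preserving $f$. Then $\MF_G(f)$ has a primitive pair whose Frobenius manifold is a germ $M(f,G)$
of a holomorphic Frobenius supermanifold with Euler field, with the following properties.
\begin{itemize}
\item[i)] The tangent algebra at the origin is the orbifold algebra $HH^*(\MF_G(f))$. The flat
coordinates range over the whole space (\ref{sectors}), the sector of $g$ having the parity of the
codimension of $V^g$.
\item[ii)] The vanishing of the twisted coordinates defines a Frobenius submanifold. Up to a
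constant factor in the metric, it is the fixed locus of $G$ in Saito's Frobenius manifold of $f$
for an invariant primitive form. The two manifolds have the same charge.
\end{itemize}
The Frobenius manifold of any other primitive pair of $\MF_G(f)$ converges as well. In particular
the formal Frobenius manifolds of [T2] converge.

\medskip
\pf
The grading by conjugacy classes gives a decomposition of lattices
$\cH(A)=\cH_e\oplus\cH_{tw}$, with $j:\cH(A_1)^G\simeq\cH_e$. The pairing of two chains is a trace on
$A=\bigoplus_kA_1k$. If the chains have classes $[g]$ and $[g']$, the operator has a diagonal block
only when $g'$ is conjugate to $g^{-1}$. So the decomposition is orthogonal. On the identity sector
the blocks give
\begin{equation}
\label{pair}
K(jx,jy)=\sum_{k\in G}K(x,ky).
\end{equation}

By Lemma \ref{opposite} there is an invariant opposite module $\cH_{1,-}$ for $\cH(A_1)$ with $\cV$
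semi--simple. The volume form of $V$ is an invariant generator of $HH_*(A_1)$. The elements which are
not generators form a hyperplane, since $\Jac(f)$ is local. So some invariant eigenvector $\omega$ of
$\cV$ is a generator. For $a\in A_1$, the number $\langle ak,j\omega\rangle$ is
$|G|\langle a,\omega\rangle$ if $k$ is the identity, and zero otherwise. This trace on $A_1\rtimes G$ is
non--degenerate. By \ref{gen}, $A$ is Calabi--Yau and $j\omega$ is a generator.

By Proposition \ref{summand} the lattice $\cH_{tw}$ is strict, so it has an opposite module. The sum of
this module and $j(\cH_{1,-}^G)$ forms a primitive pair with $j\omega$. Theorem \ref{conv} gives
$M(f,G)$, property i), and the final assertion.

For ii), let $M_1$ be the Frobenius manifold of $(A_1,\cH_{1,-},\omega)$. By the comparison theorem of
[T1], the module $\cE_1$ of its versal deformation, with connection and pairing, is Saito's. So $M_1$ is
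Saito's manifold for an invariant primitive form. Using an equivariant contraction in (\ref{ode}), we take
this deformation equivariant. Its restriction to the fixed locus $M_1^G$ is invariant, and the crossed
product with $G$ is a deformation of $A$. By versality it is induced by a formal map
$\psi:M_1^G\to M(f,G)$.

The grading by conjugacy classes and the map $j$ persist in this family and commute with the operators
(\ref{GGM}). So $\psi^*\cE$ has the horizontal direct summand $j(\cE_1|_{M_1^G})^G$, and the opposite module
respects the decomposition. The bases $s(t)$ therefore correspond under $j$. On $HH_*(A_1)^G$ this gives
$$
C_{\psi_*X}\,j=j\,C_X,\qquad \cU\,j=j\,\cU .
$$
By (\ref{frob}) we get $\tau\circ\psi=j\circ\tau$. Thus $\psi$ is, in flat coordinates, the linear inclusion
of the untwisted sector, and it preserves the product and the Euler field. By (\ref{pair}) it multiplies the
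metric by $|G|$. The charges agree because $\omega$ and $j\omega$ have the same eigenvalue. \qed

\subsubsection{Discrete torsion and parity}
\label{torsion}
The two further choices which appear in [Ka] can be included. If $\det g=\pm1$ for all $g\in G$, the parity
twist by this sign amounts to replacing $f$ by $f+y^2$, with $G$ acting on $y$ by the determinant. Theorem
\ref{main} then applies.

Now let $G\subset SL(V)$. The category twisted by a class in $H^2(G,\C^*)$ is a product of blocks of
$\MF_{\tilde G}(f)$, for a finite central extension $\tilde G$. The arguments above do not use that the action
is faithful. So each block is Calabi--Yau, and its lattice is strict. Its Hochschild cohomology is local, so
for an opposite module as in Lemma \ref{opposite} some eigenvector of $\cV$ is a generator. By Theorem
\ref{conv}, each block has a holomorphic Frobenius manifold.

\section{Explicit Examples}

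\subsection{$D_n$ from $A_{2n-3}$}
Let $f=x^{2n-2}+y^2$ with $n\ge4$, and let $G=\{\pm1\}$. On the minimal resolution of $\C^2/G$ the function $f$
has a single critical point. In the chart $v=x^2$, $w=y/x$ it is the singularity $v^{n-1}+vw^2$ of type $D_n$.
By the McKay correspondence for matrix factorizations [QV], $\MF_G(f)$ is the category of this singularity. Its
exponents differ by less than one, so there is only one graded section in Lemma \ref{opposite}, and the generator
is fixed up to a scalar. Hence $M(f,G)$ is the Frobenius manifold of type $D_n$, up to the normalization of the
metric. The submanifold of Theorem \ref{main} ii) is the fixed locus in type $A_{2n-3}$, which has dimension $n-1$.
The remaining coordinate is the twisted one. This lifts the isomorphism of algebras in [Ka], in agreement with
[Le].

\subsection{The Klein quartic}
Let $f=x^3y+y^3z+z^3x$ and let $G\subset SL_3$ be the simple group of order $168$. We read off the sectors from
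(\ref{sectors}). The untwisted sector is spanned by $1$ and the Hessian. An element of order $2$, $3$ or $4$ fixes a
line, on which $f$ has type $A_3$. The centralizer acts on this line by a sign in the first case and trivially in the
other two. So these sectors have dimensions $1$, $3$ and $3$. The two classes of order $7$ fix only the origin and give
one odd state each. Theorem \ref{main} gives a holomorphic Frobenius supermanifold of dimension $(9|2)$ and charge
$3/2$. Only two of its eleven directions are deformations of the polynomial.

\end{document}
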